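# Parisi–Sourlas dimensional reduction for random-field spin systems with Kac interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider attractive spin systems, reversible or not, in an i.i.d. random field of fixed strength on $\mathbb Z^d$, $d\le3$, with interaction range $R\to\infty$. Near the mean-field critical point, the rescaled magnetization converges to the Allen–Cahn equation forced by time-independent white noise. At and above the mean-field critical temperature, every invariant measure converges to the solution of the Parisi–Sourlas equation. We deduce dimensional reduction for the spin system. In particular, the magnetization of the three-dimensional random-field Ising–Kac model, observed along a line, converges to the pure one-dimensional $\varphi^4$ field. The proof does not use supersymmetry.

## 1. Introduction

Collet, Dai Pra and Sartori [CDS] studied a non-reversible mean-field spin system in a two-valued random field. At criticality, the magnetization multiplied by $N^{1/4}$ converges, on the time scale $N^{1/4}$, to a straight line with Gaussian slope. Without the field the limit is a cubic diffusion, on the time scale $N^{1/2}$. They suggested that disorder creates a new universality class. General field laws and the asymptotics of the invariant measure were left open.

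Physics predicts what this class should be [AIM, PS]. Thermal noise should disappear, leaving the equation $-\Delta u+V'(u)=\xi$, where $\xi$ is spatial white noise. Its correlations in dimension $d$ should be those of the pure system in dimension $d-2$. This *dimensional reduction* is not valid at all temperatures: the three-dimensional random-field Ising model orders at low temperature [BK], and the one-dimensional Ising model does not.

**Previous results.**

* *Mean field with disorder.* The linear limit of [CDS] also holds for Curie–Weiss dynamics with a finitely supported field [CD]. Moderate deviations are in [CK]. The static critical fluctuations of that reversible model were computed in [AP].
* *Kac models without disorder.* Convergence to the dynamical $\Phi^4_d$ model is known for $d=1$ [BPRS, FR], $d=2$ [MW] and $d=3$ [GMW]. Gibbs measures on the two-dimensional torus are treated in [HI].
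* *Non-reversible models without disorder.* Scalar critical limits for a reaction–diffusion process are proved in [DL, CLT].
* *Dimensional reduction.* It is proved for supersymmetric field theories with cutoffs [KLP], for the continuum equation in $d=2$ with positive mass and convex potential [ADG1], and for several higher-dimensional continuum equations [ADG2]. These proofs use supersymmetry, and [ADG1] notes that an elementary proof seemed available only in the Gaussian case. A different reduction holds for branched polymers [BI].

**What is new.** We derive the Parisi–Sourlas equation and its dynamical version from a general class of microscopic models, in infinite volume and without reversibility (Theorem 1). We then obtain dimensional reduction for these models (Corollary 3). To our knowledge, neither was known for any lattice spin system. The mean-field case settles the two questions above for the model of [CDS] on its critical line below the tricritical point. We also give a short probabilistic proof of the continuum reduction (Theorem 2), including zero mass.

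## 2. Model and results

Let $d\in\{1,2,3\}$. Let $\mathfrak j$ be a smooth, compactly supported, radial probability density on $\mathbb R^d$, with $\int x_1^2\,\mathfrak j=2\kappa$. For a large integer $R$, let $J$ be the probability on $\mathbb Z^d$ proportional to $\mathfrak j(\cdot/R)$. We also write $J$ for convolution with it. Set
$$\delta=R^{-d/(6-d)},\qquad L=R/\delta,\qquad\text{so that } L^{-d/2}=\delta^3 .$$
We include the mean-field model as "$d=0$". It has $N$ sites, $J\equiv1/N$ and $\delta=N^{-1/6}$. In that case $\Delta=0$, and white noise means a standard normal variable.

Each site carries a state $s_x\in\{-1,1\}^I$, with $I$ finite, and a field $\eta_x$. The $\eta_x$ are i.i.d., real and symmetric. One coordinate of $s_x$ is called $\sigma_x$. Coordinate $i$ of $s_x$ flips at rate $c_i(\eta_x,h_x,s_x)$, where
$$h_x=\theta\,(J\sigma)_x+b\delta^3,\qquad \theta=1-m\delta^2,$$
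and $m,b\in\mathbb R$ are fixed. Let $\nabla_i$ denote the increment of a function under the flip of coordinate $i$. The single-site generator in a frozen field $h$ is $Q_h=\sum_ic_i(\eta,h,\cdot)\nabla_i$. We assume:

* **(A1) Regularity.** Uniformly in $\eta$ and $|h|\le2$, the rates and their first four $h$-derivatives are bounded, and $e^{tQ_h}$ converges exponentially fast to a unique invariant law $\pi_{\eta,h}$.
* **(A2) Symmetry.** $c_i(-\eta,-h,-s)=c_i(\eta,h,s)$.
* **(A3) Attractiveness.** The rate $c_i$ is nondecreasing in $(h,s)$ where coordinate $i$ equals $-1$, and nonincreasing where it equals $+1$.
* **(A4) Criticality.** The function $F(h)=\mathbb E\,\pi_{\eta,h}(\sigma)$ satisfies $F(h)=h-\lambda h^3+O(h^4)$ with $\lambda>0$, and $F(h)<h$ on $(0,2]$. The variable $\zeta=\pi_{\eta,0}(\sigma)$ has variance $\alpha^2>0$.

Write $P_r=e^{rQ_0}$ and $Q^{(j)}=\frac1{j!}\partial_h^jQ_h|_{h=0}$. For bounded $\psi(\eta,s)$, put $\bar\psi(\eta)=\pi_{\eta,0}(\psi)$ and $\langle\psi\rangle=\mathbb E\bar\psi$. We will see that
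$$k(r)=\langle Q^{(1)}P_r\sigma\rangle,\qquad r\ge0,$$
is a probability density. Let $\tau$ be its mean, and put
$$V(y)=\tfrac m2y^2+\tfrac\lambda4y^4-by .$$
The limit equations, with $\xi$ a white noise on $\mathbb R^d$, are
$$\tau\partial_tu=\kappa\Delta u-V'(u)+\alpha\xi,\qquad u(0,\cdot)=0,\tag{1}$$
$$-\kappa\Delta u+V'(u)=\alpha\xi\qquad(m\ge0).\tag{2}$$
Each has a unique continuous solution (Lemma 4). For random variables, $\|\cdot\|_p$ is the $L^p$ norm over all the randomness.

**Theorem 1 (universality).** Assume (A1)–(A4) and $0\le d\le3$. For each $\delta$, one can couple $\eta$ with $\xi$ so that the following hold for every $p<\infty$ as $\delta\to0$. The spins are conditionally independent of $\xi$ given $\eta$.

**(a)** Let $m,b\in\mathbb R$, start from $\bigotimes_x\pi_{\eta_x,0}$, and let $u$ solve (1). For every $T<\infty$,
$$\sup_{0\le t<T}\sup_x\big\|\delta^{-1}(J\sigma)_x(\delta^{-2}t)-u(t,x/L)\big\|_p\to0 .$$
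If $m\ge0$, one may take $T=\infty$.

**(b)** Let $m\ge0$ and let $u$ solve (2). Under any measurable family $(\nu_\eta)$ of invariant measures,
$$\sup_x\big\|\delta^{-1}(J\sigma)_x-u(x/L)\big\|_p\to0 .$$

In particular, the thermal variance of the rescaled magnetization tends to zero.

Put $\Theta=4\pi\kappa/\alpha^2$ and
$$\mathcal H=-\frac1{2\Theta\kappa}\frac{d^2}{dy^2}+\Theta V(y),$$
with eigenvalues $E_0<E_1<\cdots$ and normalized eigenfunctions $\Omega_j$. The stationary ground-state diffusion of $\mathcal H$ is the $\varphi^4_1$ field, with formal density $\exp(-\Theta\int(\frac\kappa2\varphi'^2+V(\varphi)))$.

**Theorem 2.** Let $m\ge0$ and let $u$ solve (2). If $d=2$, then $u(0)$ has density proportional to $e^{-\Theta V}$. If $d=3$, the restriction of $u$ to any line is the $\varphi^4_1$ field.

The case $d=2$, $m>0$ is due to [ADG1]. Theorems 1(b) and 2 together give the main consequence.

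**Corollary 3 (dimensional reduction).** Let $m\ge0$. Sample $\eta$, and then sample the spins from any invariant measure $\nu_\eta$. The following limits hold as $R\to\infty$, in finite-dimensional distributions and with all moments.

* If $d=2$, then $R^{1/2}(J\sigma)_0$ converges to the law with density proportional to $e^{-\Theta V}$.
* If $d=3$ and $e$ is a unit vector, then $z\mapsto R\,(J\sigma)_{\lfloor R^2ze\rfloor}$ converges to the $\varphi^4_1$ field. In particular,
$$R^2\,\mathbb E\big[(J\sigma)_0(J\sigma)_{\lfloor R^2x\rfloor}\big]\to\sum_{j\ge0}\langle\Omega_j,y\,\Omega_0\rangle^2e^{-(E_j-E_0)|x|}.$$

Up to constants, these are the equilibrium laws of the critical limits of the pure models in dimensions $0$ and $1$.

**Example 1: the random-field Ising model.** Let $\eta$ be centered Gaussian with any positive variance. Take $s=\sigma$, $\beta=1/\mathbb E\cosh^{-2}\eta$, and $c=e^{-\sigma(\beta h+\eta)}/(2\cosh\eta)$. The self-interaction in $h_x$ only multiplies this rate by a constant. Hence every Gibbs measure with formal weight
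$$\exp\Big(\frac{\beta\theta}2\sum_{x\ne y}J(x-y)\sigma_x\sigma_y+\sum_x(\eta_x+\beta b\delta^3)\sigma_x\Big)$$
is reversible, and so invariant. Conditions (A1)–(A3) are immediate.

Here $F(h)=\mathbb E\tanh(\beta h+\eta)$. Up to scaling, $F'$ is a convolution of even unimodal functions, so it is nonincreasing on $h>0$. If $g$ is the density of $\eta$, then $F'''(0)=-\beta^3\int(\cosh^{-2})'g'<0$. Thus (A4) holds.

**Example 2: the model of [CDS].** Here $s=(\sigma,\omega)$, and the two rates are $e^{-\beta\sigma\omega}$ and $e^{-\gamma\omega(h+\eta)}$, with $\beta,\gamma>0$. Allow any nondegenerate symmetric field law such that
$$\cosh^2(\gamma\eta)<\tfrac32\ \text{ a.s.},\qquad\gamma\tanh\beta\;\mathbb E\cosh^{-2}(\gamma\eta)=1 .$$
For two-valued fields, this is exactly the critical line below the tricritical point. Again (A1)–(A3) are immediate. With $z=2\gamma h$,
$$F(h)=\tanh\beta\;\mathbb E\frac{\sinh z}{\cosh z+\cosh2\gamma\eta}.$$
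For $1\le a<2$, the odd series $(1+a)\sinh z-z(\cosh z+a)$ has no linear term, and all its other coefficients are negative. This gives (A4).

For $d=0$ and $m=b=0$, write $M_N$ for the magnetization. Then $N^{1/6}M_N(N^{1/3}t)$ converges to the solution of $\tau\dot u=-\lambda u^3+\alpha\xi$. Under the invariant measure, $N^{1/6}M_N$ converges to $(\alpha\xi/\lambda)^{1/3}$. The straight line of [CDS] corresponds to the initial tangent of this trajectory.

**Scope.** The results concern the limit $R\to\infty$, not critical exponents at fixed $R$. We do not identify the invariant measures for $m<0$, where $V$ is not convex. We do not treat $d=4,5$, where (2) requires renormalization [GH].

## 3. The limit equations

We treat both parts of Theorem 1 together. In case (a), put $\chi(t)=1_{t\ge0}$ and extend $u$ by zero to $t<0$. In case (b), put $\chi\equiv1$ and regard $u$ as constant in time. Define
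$$\mathcal GY(t)=\int_0^\infty e^{-r}e^{r\kappa\Delta}Y(t-\tau r)\,dr,\qquad X=\alpha\,\mathcal G(\chi\xi),\qquad f(y)=(1-m)y-\lambda y^3 .$$

We use the Keller–Osserman bound. Suppose that a continuous function $w$ satisfies $(\tau\partial_t-\kappa\Delta)w\le-cw^3$ weakly where $w>M\ge0$, in the ball $B(x,r)$. Suppose also that $w$ is time-independent or vanishes at $t=0$. Then
$$w(t,x)\le M+C/r.\tag{3}$$
Indeed, for large $C$, the function $M+Cr/(r^2-|\cdot-x|^2)$ is a supersolution that is infinite on the boundary of the ball.

**Lemma 4.** Equations (1) and (2) have unique continuous solutions. They satisfy
$$u=X+\mathcal G(f(u)+\chi b),\tag{4}$$
and $(t,x)\mapsto u(t,x)$ is bounded and uniformly continuous into every $L^p$.

*Proof.* The case $d=0$ is elementary. For $1\le d\le3$, the field $X_\infty=\alpha(1-\kappa\Delta)^{-1}\xi$ is stationary, Gaussian and Hölder continuous. In case (b), $X=X_\infty$. In case (a), $X(t)=X_\infty-e^{t(\kappa\Delta-1)/\tau}X_\infty$ for $t\geq0$. So $X$ grows at most polynomially, and $\sup_t\sup_{B(x,1)}|X|$ has all moments, uniformly in $x$.

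The equation for $v=u-X$ is
$$(\tau\partial_t-\kappa\Delta)v=X-V'(v+X).$$
If $X$ is truncated to be bounded, large constants give sub- and supersolutions, so a solution exists. By (3),
$$|v(t,x)|\le C\big(1+\sup_t\sup_{B(x,1)}|X|\big),$$
uniformly in the truncation. Interior regularity lets us remove the truncation. This gives existence, the moment bounds, and (4). Uniform continuity follows from (4), because $\mathcal G$ is convolution with an integrable function.

Let $w$ be the difference of two solutions, multiplied by $e^{-|m|t/\tau}$ in case (a). Then $(\tau\partial_t-\kappa\Delta)w\le-\lambda w^3/4$ where $w>0$. Letting $r\to\infty$ in (3), with $M=0$, proves uniqueness. ∎

By uniqueness, the joint law of $(\xi,u)$ is invariant under translations and rotations.

## 4. Proof of Theorem 1

We derive a closed equation with memory for $h$ and compare it with (4). The main difficulty is a term that multiplies $h$ by microscopic noise. In $d=3$, its pointwise size exceeds that of the terms we need to keep.

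### 4.1 Conventions

We run the process for all $t\in\mathbb R$. In case (b) it is stationary. In case (a), for $t<0$, the sites are independent stationary $Q_0$-chains and we set $h=0$. Thus in both cases
$$h=\chi\,(\theta J\sigma+b\delta^3).$$
Put $\rho=\delta^{3-d/2}$. This equals $R^{-d/2}$, or $N^{-1/2}$ if $d=0$. Note that $\rho\le\delta^{3/2}$.

For a random field $Y$, let $\|Y\|_p^*=\sup_{t,x}\|Y_x(t)\|_p$. Borrowing notation from random matrix theory, we write $Y\prec a$, or $Y=O_\prec(a)$, if
$$\|Y\|^*_p\le C_{p,\varepsilon}\,\delta^{-\varepsilon}a\qquad\text{for all }p\ge2,\ \varepsilon>0.$$
Such bounds can be multiplied (Hölder) and integrated (Minkowski). They imply that each event $\{|Y_x(t)|>\delta^{-\varepsilon}a\}$ has probability $O(\delta^\infty)$, meaning smaller than any power of $\delta$.

We use Burkholder's inequality $\|\sum_j d_j\|_p\le C(\sum_j\|d_j\|_p^2)^{1/2}$ for martingale differences, and its version for jump processes, Kunita's inequality. To state the latter, let $\widetilde{\mathcal N}_{x,i}$ be the compensated process counting flips of coordinate $i$ at $x$. If $H$ is predictable and $\|H_{x,i}(t)\|_p\le g(t,x)$, then
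$$\Big\|\sum_{x,i}\int H_{x,i}\,d\widetilde{\mathcal N}_{x,i}\Big\|_p\le C\big(\|g\|_{L^2}+\|g\|_{L^p}\big).\tag{5}$$
The norms of $g$ refer to Lebesgue measure times counting measure.

Call $Y$ *$\ell$-smooth* if, for every $j\ge0$, its spatial differences of order $j$ are $\prec\delta^{-C}\ell^{-j}$, with $C$ independent of $j$. For $d=0$, this means that $Y\prec\delta^{-C}$ and $Y$ is constant in space.

On $[-\pi,\pi]^d$ we have the standard bounds $|\hat J(q)|\le1-c\min(R^2|q|^2,1)$ and $|\hat J(q)|\le C_l(1+R|q|)^{-l}$ for every $l$. By Fourier inversion, the differences of order $j$ of the convolution power $J^n$ are bounded by $C_j(R\sqrt n)^{-j-d}$. Its support has $O((Rn)^d)$ points. Consequently
$$\|J^n\|_{\ell^2}\le C\rho n^{-d/4},\qquad\|J^n\|_{\ell^\infty}\le C\rho^2,\tag{6}$$
and $J^nY$ is $R\sqrt n$-smooth whenever $Y\prec\delta^{-C}$ and $1\le n\le\delta^{-1}$. Products of finitely many time shifts of $h$ are $R$-smooth.

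### 4.2 A first bound

**Lemma 5.** $h\prec\delta^{1/2}$.

*Proof.* Fix a small $\varepsilon>0$ and put $a_*=\delta^{1/2-\varepsilon}$. By (A4), $F(a)\le a-ca^3$ on $[0,2]$. Put $\epsilon_*=ca_*^3/4$. For small $\delta$,
$$\theta F(a)+b\delta^3\le a-2\epsilon_*\qquad(a_*\le a\le2).$$

Use the monotone graphical construction [L]. Let $s_y^a$ be the $Q_a$-chain driven by the clocks at $y$, started at time $t_0$ from the top state. On the event that $h\le a$ in a box $\Lambda\times[t_0,t_1]$, assumption (A3) gives $s_y\le s_y^a$ in that box.

After averaging over $\eta$, the chains $s^a_y$ are i.i.d. For $t\ge t_0+\delta^{-1}$ we have $\mathbb E\sigma_y^a(t)=F(a)+O(\delta^\infty)$. Since $\epsilon_*\ge c'\delta^{-3\varepsilon}\rho$, Hoeffding's inequality gives
$$(J\sigma^a)_x(t)\le F(a)+\epsilon_*/4$$
outside probability $O(\delta^\infty)$.

Apply this on a time grid of mesh $\delta^2$. By Hoeffding again, the $J$-weighted fraction of sites whose clocks ring in a given grid interval is at most $\epsilon_*/8$, outside probability $O(\delta^\infty)$. A union bound now shows the following for boxes of size polynomial in $\delta^{-1}$. Outside probability $O(\delta^\infty)$, if $h\le a$ in the box, then $h\le a-\epsilon_*$ in the box obtained by removing a spatial margin $CR$ and an initial time interval of length $2\delta^{-1}$.

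Start from $h\le2$ and iterate polynomially many times. At any given point we get $h\le a_*$, outside probability $O(\delta^\infty)$. The lower bound is symmetric. ∎

### 4.3 The microscopic noise

For bounded $\psi(\eta,s)$, write $\psi_x(t)=\psi(\eta_x,s_x(t))$, and let $|\psi|$ be its supremum norm. Call $\psi$ even or odd according to its behavior under $(\eta,s)\mapsto(-\eta,-s)$. By (A2), $P_r$ and $\nabla_i$ preserve parity, $Q^{(j)}$ multiplies parity by $(-1)^j$, and $\langle\psi\rangle=0$ for odd $\psi$. By (A1), $|\nabla_iP_r\psi|\le Ce^{-cr}|\psi|$.

Dynkin's formula for $t'\mapsto(P_{t-t'}\psi)_x(t')$ gives
$$\psi_x(t)=\langle\psi\rangle+W_x^\psi(t)+\int_0^\infty\big[(Q_{h_x(t-r)}-Q_0)P_r\psi\big]_x(t-r)\,dr,\tag{7}$$
where
$$W^\psi_x(t)=\bar\psi(\eta_x)-\langle\psi\rangle+M^\psi_x(t),\qquad M_x^\psi(t)=\sum_i\int_{-\infty}^t(\nabla_iP_{t-t'}\psi)_x(t'-)\,d\widetilde{\mathcal N}_{x,i}(t').$$
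In particular, $W^\sigma=\zeta+M^\sigma$. Independence of the $\eta_x$ and (5) give, for deterministic weights $w_x$,
$$\Big\|\sum_xw_xW_x^\psi(t)\Big\|_p\le C|\psi|\,\|w\|_{\ell^2}.\tag{8}$$

The next lemma allows smooth random weights, with arbitrary dependence on the noise.

**Lemma 6.** Let $1\le n\le\delta^{-1}$. Let $Y$ be $R\sqrt n$-smooth, with $Y\prec a$ and $a\ge\delta^C$. Then, uniformly in $t,t'$,
$$J^n\big(Y(t)W^\psi(t')\big)\prec a\rho n^{-d/4}|\psi| .$$

*Proof.* For $d=0$, use (8) and Hölder. Otherwise put $\ell=R\sqrt n$ and fix a small $\varepsilon>0$. By Hoeffding, $J^n$ has mass $O(\delta^\infty)$ outside the ball of radius $\delta^{-\varepsilon}\ell$. Cover this ball by $O(\delta^{-2d\varepsilon})$ cubes of side about $\delta^\varepsilon\ell$.

On each cube, interpolate $Y$ by a polynomial of degree $l$ in each variable, at $(l+1)^d$ evenly spaced lattice points. The Lagrange basis polynomials are deterministic and bounded by $C_l$. By the discrete Taylor formula, the interpolation error is $\prec\delta^{-C+\varepsilon l}$, which is negligible for large $l$.

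Each remaining term is one value of $Y$ times a sum of the form (8), with weights bounded by $C_lJ^n$. Apply Hölder and (6), and sum over the cubes. Since $\varepsilon$ is arbitrary, the claim follows. ∎

Symmetry gives a further cancellation in products of two noises.

**Lemma 7.** Let $\psi$ be even and let $(c_{yz})$ be a deterministic, finitely supported array. For all $t_1,t_2$,
$$\Big\|\sum_{y,z}c_{yz}W_y^\psi(t_1)W_z^\sigma(t_2)\Big\|_p\le C|\psi|\Big(\|c\|_{\ell^2}+\|h\|_p^*\sum_y|c_{yy}|\Big).$$

*Proof.* Normalize $|\psi|=1$. Split each $W$ into its function of $\eta$ and its martingale part.

Consider first the product of the two functions of $\eta$. Order the sites and apply Burkholder's inequality twice to the sums over $y<z$ and $y>z$. This gives $C\|c\|_{\ell^2}$. The diagonal terms are independent, and they are centered because $(\bar\psi-\langle\psi\rangle)\zeta$ is odd. They obey the same bound.

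For the mixed term containing $M_z^\sigma$, apply (5). By independence, the coefficient of $M^\sigma_z$ has $L^p$ norm at most $C(\sum_yc_{yz}^2)^{1/2}$. This again gives $C\|c\|_{\ell^2}$. The other mixed term is symmetric.

The product of the martingale parts is a sum of two iterated integrals and a quadratic covariation. Two applications of (5) bound each iterated integral by $C\|c\|_{\ell^2}$. Distinct sites never jump together, so the covariation involves only $y=z$. Its compensated part is bounded by $C\|c\|_{\ell^2}$, by (5).

In the compensator, replace the rates by their values at $h=0$. This costs $C\|h\|_p^*\sum_y|c_{yy}|$ and leaves
$$\int_{-\infty}^{t_1\wedge t_2}\sum_yc_{yy}\,g^t_y(t)\,dt,\qquad g^t=\sum_ic_i(\cdot,0,\cdot)\,\nabla_iP_{t_1-t}\psi\;\nabla_iP_{t_2-t}\sigma .$$
The function $g^t$ is odd, so $\langle g^t\rangle=0$. Moreover $\int|g^t|\,dt\le C$. By (7), $g_y^t(t)-W_y^{g^t}(t)$ has $L^p$ norm at most $C\|h\|_p^*|g^t|$. Now apply (8). ∎

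### 4.4 A closed equation for $h$

We first record the properties of $k$. By (A3), $P_r\sigma$ is increasing, and $\partial_hc_i$ has the same sign as $\nabla_iP_r\sigma$. So $k\ge0$. Both $k$ and $k'$ decay exponentially.

Suppose now that
$$h\prec a,\qquad\delta\le a\le\delta^{1/2}.\tag{9}$$
Apply (7) to $\sigma$, expand $Q_h$ in powers of $h$, and apply (7) again to each coefficient. Continue up to total degree three in $h$. The remainder is $\prec a^4$.

Each term of degree $j\ge1$ is an integral over $r_1,\dots,r_l$ of a product of $j$ time shifts of $h$, multiplied by $\langle\psi\rangle+W^\psi$. Here
$$\psi=Q^{(j_l)}P_{r_l}\cdots Q^{(j_1)}P_{r_1}\sigma,\qquad j_1+\dots+j_l=j,\qquad|\psi|\le Ce^{-c(r_1+\dots+r_l)} .$$
For $j=2$, the function $\psi$ is odd, so $\langle\psi\rangle=0$. For $j=2,3$, the terms containing $W^\psi$ are $\prec a^2\rho$ after convolution with $J$, by Lemma 6. Therefore
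$$J\sigma=JW^\sigma+Kh+B[h]+J\mathcal C+O_\prec(a^4+a^2\rho).\tag{10}$$
Here, with the even function $\psi_r=Q^{(1)}P_r\sigma$,
$$KY(t)=\int_0^\infty k(r)JY(t-r)\,dr,\qquad B[Y](t)=\int_0^\infty J\big(YW^{\psi_r}\big)(t-r)\,dr,$$
$$\mathcal C(t)=\int h(t-t_1)h(t-t_2)h(t-t_3)\,\Gamma(dt_1,dt_2,dt_3).$$
The signed measure $\Gamma$ on $[0,\infty)^3$ does not depend on $\delta$ and has exponential tails.

Apply the same expansion to one stationary chain in a constant field $h$, and take expectations. Comparison with (A4) shows that $\int k=1$ and that $\Gamma$ has total mass $-\lambda$. In particular, $K$ averages over one step of a space-time random walk.

We have $|\hat k(\omega)|\le\min(1-c(\omega^2\wedge1),\,C/|\omega|)$. Hence, for $r\ge0$,
$$\|k^{*n}\|_{L^\infty}\le Cn^{-1/2},\qquad\|k^{*n}-k^{*n}(\cdot-r)\|_{L^1}\le C(1+r)n^{-1/4}.\tag{11}$$
For the second bound, Plancherel gives the $L^2$ bound $Crn^{-3/4}$ when $n\ge2$. The mass of $k^{*n}$ outside $[0,2\tau n]$ is at most $C/n$, and Cauchy–Schwarz completes the estimate.

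Define
$$G=\sum_{j\ge0}(1-\delta^2)^jK^j,\qquad U=h/\delta,\qquad X_\delta=\delta^{-1}G(\chi J\zeta).$$

**Proposition 8.** Suppose that $U\prec A$, where $1\le A\le\delta^{-1/2}$. Then
$$U=X_\delta+\delta^2G\big(Kf(U)+\chi b+\mathcal E\big)+\mathcal E',\qquad\mathcal E\prec A^3\delta^{1/10},\quad\mathcal E'\prec A\delta^{1/10}.$$
In case (a), both errors vanish for $t<0$.

*Proof.* The bound (9) holds with $a=\delta A$. The operators above only use the past, so $Kh$, $B[h]$ and $\mathcal C$ vanish where $\chi=0$. The same is true of all errors below.

Lemma 6 gives $B[h]\prec a\rho$. Thus (10) implies
$$h=Kh+\chi JW^\sigma+O_\prec(a\rho+a^3).$$
Iterating $n$ times gives
$$h=K^nh+Z+Z',\qquad Z=\sum_{l<n}K^l(\chi JW^\sigma),\qquad Z'\prec n(a\rho+a^3).\tag{12}$$
For $n\le\delta^{-1}$, the field $Z'$ is $R$-smooth, because the other three terms are.

*Step 1: the cubic term.* Take $n=\lfloor\delta^{-2/5}\rfloor$ in (12). By (8), $Z\prec n\rho$. Using (11),
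$$h(t)-h(t-r)\prec a(1+r)n^{-1/4}+n(\rho+a^3)\le C(1+r)a\delta^{1/10}.$$
Hence $J\mathcal C=-\lambda K(h^3)+O_\prec(a^3\delta^{1/10})$. Also $a^4+a^2\rho\le2a^3\delta^{1/2}$ and $\theta-1=O(\delta^2)$. So (10) becomes
$$h=K(\theta h-\lambda h^3)+\chi\,(b\delta^3+J\zeta+JM^\sigma)+B[h]+O_\prec(a^3\delta^{1/10}).\tag{13}$$

*Step 2: thermal noise.* The field $K^j(\chi JM^\sigma)$ is a stochastic integral. Its integrand is bounded by $J^{j+1}$ in space, times the convolution of $k^{*j}$ with $Ce^{-cr}1_{r\ge0}$ in time. By (5), (6) and (11), its $L^p$ norm is at most $C\rho(j+1)^{-(d+1)/4}$. Summing over $j$,
$$G(\chi JM^\sigma)\prec\rho\,\delta^{-2+(d+1)/2}=\delta^{3/2}.$$

*Step 3: the multiplicative term.* Now take $n=\lfloor\delta^{-4/5}\rfloor$ in (12), and write
$$B[h]=B[Z']+B[K^nh]+B[Z].$$
Lemma 6 gives
$$B[Z']\prec n(a\rho+a^3)\rho\le2a^3\delta^{1/5}.$$

The field $K^nh$ is $R\sqrt n$-smooth. By Lemma 6, $K^jB[K^nh]\prec a\rho$ for all $j$, and $K^jB[K^nh]\prec a\rho n^{-d/4}$ for $j\ge n$. Since $\rho n^{-d/4}\le C\delta^{3-3d/10}\le C\delta^{21/10}$,
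$$GB[K^nh]\prec na\rho+\delta^{-2}a\rho n^{-d/4}\le Ca\delta^{1/10}.$$

Finally, $GB[Z]$ is a sum over $j\ge0$ and $l<n$, with weights $(1-\delta^2)^j$, of time integrals of the quadratic forms in Lemma 7. Their coefficients are $c_{yz}=J^{j+1}(x-y)J^{l+1}(y-z)$. By (6),
$$\|c\|_{\ell^2}\le C\rho^2(j+1)^{-d/4},\qquad\sum_yc_{yy}\le C\rho^2 .$$
Since $\sum_j(1-\delta^2)^j\rho(j+1)^{-d/4}\le C\delta$, we obtain
$$GB[Z]\prec n(\rho\delta+\delta^{-2}a\rho^2)\le Ca\delta^{1/5}.$$

To finish, subtract $(1-\delta^2)Kh$ from both sides of (13), apply $G$, and divide by $\delta$. Let $\delta^3\mathcal E$ be the sum of $B[Z']$ and the remainder in (13), and let
$$\delta\,\mathcal E'=G\big(\chi JM^\sigma+B[K^nh]+B[Z]\big).\qquad∎$$

### 4.5 Coupling with white noise

Put $u^\circ_x(t)=u(\delta^2t,x/L)$, and define $X^\circ$ from $X$ in the same way.

**Lemma 9.** There is a coupling of $\eta$ and $\xi$ such that, for every $p$,
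$$\big\|X_\delta+\delta^2G(Kf(u^\circ)+\chi b)-u^\circ\big\|_p^*\to0 .$$

*Proof.* The operator $\delta^2GK$ averages over a space-time random walk run for a geometric number of steps. Rescale time by $\delta^2$ and space by $1/L$. By the law of large numbers and the central limit theorem, its kernel converges weakly to that of $\mathcal G$.

By Lemma 4, $f(u)$ is bounded and uniformly continuous into $L^p$. Hence the terms containing $f$ converge uniformly to the corresponding term of (4). The terms containing $\chi b$ also converge uniformly, because the limiting time distribution is continuous. It remains to arrange that $\|X_\delta-X^\circ\|_p^*\to0$.

Partition $\mathbb Z^d$ into cubes $\Lambda$ of side $R$. The variables $\zeta_y$ are bounded, centered and i.i.d. By the central limit theorem and quantile coupling, we can arrange, independently over the cubes, that
$$R^{-d/2}\sum_{y\in\Lambda}\zeta_y-\alpha\,\delta^{-d/2}\xi(\Lambda/L)\to0\quad\text{in every }L^p .$$
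Here $\Lambda/L$ is the corresponding continuum cube, of side $\delta$. For $d=0$, use a single block and replace $R^{-d/2}$ by $N^{-1/2}$. For $g$ constant on the continuum cubes, Burkholder's inequality gives
$$\Big\|\delta^3\sum_yg(y/L)\zeta_y-\alpha\xi(g)\Big\|_p\le o(1)\|g\|_{L^2}.$$

When $\delta^2j\to r>0$, the function $L^dJ^{j+1}(\lfloor L\,\cdot\rfloor)$ converges in $L^2$ to the kernel of $e^{r\kappa\Delta}$. Indeed, the bounds on $\hat J$ give uniform convergence by Fourier inversion, and both functions are probability densities. Approximating the heat kernel by its cube averages yields
$$\big\|\delta^{-3}(J^{j+1}\zeta)_x-\alpha(e^{\delta^2j\kappa\Delta}\xi)(x/L)\big\|_p\to0,$$
uniformly in $x$ and for $\delta^2j$ in compact subsets of $(0,\infty)$.

Now write
$$X_\delta(t)=\sum_{j\ge0}\delta^2(1-\delta^2)^j\,(K^j\chi)(t)\;\delta^{-3}J^{j+1}\zeta .$$
By (6), the last factor has $L^p$ norm at most $C(\delta^2(j+1))^{-d/4}$, and $e^{-r}r^{-d/4}$ is integrable. By the law of large numbers, $(K^j\chi)(t)-\chi(t-\tau j)\to0$ uniformly when $\delta^2j$ is bounded and $\delta^2|t-\tau j|$ is bounded below. Hence this Riemann sum converges to the integral defining $X^\circ$, uniformly in $(t,x)$. ∎

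### 4.6 Conclusion of the proof

Suppose that $U\prec A$ with $1\le A\le\delta^{-1/2}$. By Proposition 8 and Lemma 9,
$$U=u^\circ+D+w,\qquad w=\delta^2G\big(K(f(U)-f(u^\circ))+\mathcal E\big),\qquad\|D-\mathcal E'\|_p^*\to0 .$$
Put $u'=u^\circ+D$. Then $f(U)-f(u')=(1-q)w$, where
$$q=m+\lambda(U^2+Uu'+u'^2)\ge m+\lambda w^2/4 .$$
Inverting $G$ gives
$$w=K\big((1-\delta^2q)w\big)+\delta^2g,\qquad g=K\big(f(u')-f(u^\circ)\big)+\mathcal E.\tag{14}$$
By Lemma 4 and Hölder,
$$\|g\|_p^*\le C\big(\|D\|_{3p}^*+(\|D\|^*_{3p})^3\big)+\|\mathcal E\|_p^* .\tag{15}$$

We have $w\prec A$ and $q\prec A^2\le\delta^{-1}$. So at each point $\delta^2q\le1$ outside probability $O(\delta^\infty)$. Put $m_-=\max(-m,0)$ and $\vartheta=1+m_-\delta^2$. When $\delta^2q\le1$,
$$0\le1-\delta^2q\le\vartheta\,(1-\lambda\delta^2w^2/8).$$
Therefore, at each point,
$$\mathbb E|(1-\delta^2q)w|^p\le\vartheta^p\big(\mathbb E|w|^p-\tfrac\lambda8\delta^2\,\mathbb E|w|^{p+2}\big)+O(\delta^\infty).$$
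Jensen's inequality turns this into
$$\|(1-\delta^2q)w\|_p\le\vartheta\big(\|w\|_p-c_p\delta^2\|w\|_p^3\big)+O(\delta^\infty).\tag{16}$$

For small $\delta$, we have $\|w\|_p^*\le\delta^{-2/3}$, and $y\mapsto y-c_p\delta^2y^3$ is increasing on $[0,\delta^{-2/3}]$. Since $K$ is an average, (14) and (16) imply
$$c_p(\|w\|_p^*)^3\le m_-\|w\|_p^*+\|g\|_p^*+o(1).\tag{17}$$

By (15), $g\prec1+A^3\delta^{1/10}$. So (17) improves $U\prec A$ to
$$U\prec\max(1,A\delta^{1/30}).$$
Lemma 5 lets us start with $A=\delta^{-1/2}$. After fifteen iterations, $U\prec1$.

We may now take $A=1$. Then $\|D\|_p^*\to0$ and $\|g\|_p^*\to0$ for every $p$. If $m\ge0$, (17) gives $\|w\|_p^*\to0$.

If $m<0$, we are in case (a). The bounded function $\omega(t)=\sup_x\|w_x(t)\|_p$ vanishes for $t<0$. By (14) and (16),
$$\omega(t)\le\vartheta\int_0^\infty k(r)\omega(t-r)\,dr+o(\delta^2).$$
For a large constant $C_0$, we have $\vartheta\int k(r)e^{-C_0\delta^2r}dr\le1-\delta^2$. Hence $\sup_te^{-C_0\delta^2t}\omega(t)\to0$.

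In both cases, $U-u^\circ\to0$ in $L^p$, uniformly on the required time interval. Finally, $\delta^{-1}J\sigma=(U-b\delta^2)/\theta$ where $\chi=1$. This proves Theorem 1. ∎

## 5. Proof of Theorem 2

The substitution $u(x)=\alpha\kappa^{-d/4}\tilde u(x/\sqrt\kappa)$ reduces the claim to $\kappa=\alpha=1$ and $\Theta=4\pi$, with a potential of the same form. Write $x=(y,z)$, with $y\in\mathbb R^2$ and $z\in\mathbb R^{d-2}$, and put $\varphi(z)=u(0,z)$. In this section $\langle\cdot,\cdot\rangle$ is the pairing in $L^2(\mathbb R^d)$, and $D$ is the Malliavin derivative. Until Step 4, assume $m>0$.

**Step 1: the derivative of $u$.** For a continuous function $q\ge m$, let $G_q$ be the Green function of $-\Delta+q$. It is symmetric, and $0\le G_q\le G_m$ by the Feynman–Kac formula. The convolution kernel $G_m$ decays exponentially, and it belongs to $L^2$ because $d\le3$. By the maximum principle, for $g\in L^2$, the unique polynomially bounded solution of $(-\Delta+q)w=g$ is $G_qg$.

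Replace $\xi$ by $\xi+\varepsilon g$. The difference quotient of $u$ solves such an equation, with $q$ an average of values of $V''\ge m$. It is therefore bounded by $C\|g\|_{L^2}$. By dominated convergence it tends to $\mathsf Gg$, where $\mathsf G=G_{V''(u)}$.

A square-integrable functional that is Lipschitz along the Cameron–Martin space belongs to the Malliavin space $\mathbb D^{1,2}$ [Bo, §5.11]. Thus $u(x)\in\mathbb D^{1,2}$ and $Du(x)=\mathsf G(x,\cdot)$. The resolvent identity also gives
$$\mathbb E|G_m(x-x')-\mathsf G(x,x')|\le3\lambda\,\mathbb E[u(0)^2]\,\|G_m\|_{L^2}^2 .\tag{18}$$

**Step 2: a Ward identity.** Fix $\Phi=\Phi(\varphi(z_1),\dots,\varphi(z_n))$, with $\Phi\in C_b^1$. Define
$$\mathsf C(x)=\mathbb E[\Phi\,u(x)],\qquad\mathsf A(x)=\mathbb E[D_x\Phi]=\sum_j\mathbb E\big[\partial_j\Phi\;\mathsf G((0,z_j),x)\big].$$
We claim that, as distributions,
$$y\,\mathsf A=-2\nabla_y\mathsf C.\tag{19}$$
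In the physics literature this relation is a consequence of supersymmetry. We derive it from translation invariance.

Fix $\phi\in C_c^\infty(\mathbb R^d)$ and $i\in\{1,2\}$. Put $H=\langle u,\phi\rangle$ and $w=DH=\mathsf G\phi$. The function $w$ decays exponentially. The energy identity $\int(|\nabla w|^2+V''(u)w^2)=\langle\phi,w\rangle$ bounds $\|\nabla w\|_{L^2}$ by a deterministic constant.

We first show that, for every $\Psi\in\mathbb D^{1,2}$,
$$\mathbb E\langle D\Psi,\partial_iw\rangle=\mathbb E\big[\Psi\,\langle u,\partial_i\phi\rangle\big].\tag{20}$$
By density, take $\Psi=P(\xi(g_1),\dots,\xi(g_l))$, with $P$ a polynomial and $g_j\in C_c^\infty$. Translating $\phi$ and all the $g_j$ together leaves $\mathbb E[\Psi H]$ unchanged. Differentiating in direction $i$ gives
$$\mathbb E\big[\Psi\,\langle u,\partial_i\phi\rangle\big]=-\sum_j\mathbb E\big[H\,\partial_jP\;\xi(\partial_ig_j)\big].$$
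By Gaussian integration by parts, the right side equals
$$-\mathbb E\langle w,\partial_iD\Psi\rangle-\sum_{j,j'}\mathbb E[H\,\partial_j\partial_{j'}P]\,\langle g_{j'},\partial_ig_j\rangle .$$
The double sum vanishes, because $\langle g_{j'},\partial_ig_j\rangle$ is antisymmetric in $(j,j')$. This proves (20).

Next,
$$(-\Delta+V''(u))(y_iw)=y_i\phi-2\partial_iw .$$
Hence $\mathsf G(y_i\phi-2\partial_iw)=y_iw$, and this function vanishes at every point $(0,z_j)$. By the chain rule,
$$\langle D\Phi,\,y_i\phi-2\partial_iw\rangle=0 .$$
Take expectations and use (20) with $\Psi=\Phi$. We get $\int\mathsf A\,y_i\phi=2\int\mathsf C\,\partial_i\phi$, which is (19).

**Step 3: the Schwinger–Dyson equation in dimension $d-2$.** Multiply (2) by $\Phi$ and take expectations. Gaussian integration by parts gives
$$-\Delta\mathsf C+\mathbb E[\Phi\,V'(u)]=\mathsf A .$$
Since $y$ has exactly two components, (19) gives $-\Delta_y\mathsf C=\mathsf A+\frac12y\cdot\nabla_y\mathsf A$. The terms $\mathsf A$ cancel, leaving
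$$\mathbb E[\Phi\,V'(u)]-\Delta_z\mathsf C=-\tfrac12\,y\cdot\nabla_y\mathsf A .$$

For $d=3$, integrate against $g(z)$, with $g\in C_c^\infty(\mathbb R)$. For $d=2$, omit this integration and take $g=1$, $g''=0$. The left side becomes a continuous function $e(y)$. Let $a(r)$ be the average of $\int\mathsf A(y,z)g(z)\,dz$ over the circle $|y|=r$. Then $ra'(r)\to-2e(0)$ as $r\to0$, so
$$a(r)=(2e(0)+o(1))\log(1/r).$$
On the other hand, (18) and the explicit singularity of $G_m$ give
$$a(r)=\frac1{2\pi}\log(1/r)\sum_j\mathbb E[\partial_j\Phi]\,g(z_j)+O(1).$$
Comparing coefficients,
$$\sum_j\mathbb E[\partial_j\Phi]\,g(z_j)=4\pi\,\mathbb E\Big[\Phi\int\big(V'(\varphi)g-\varphi g''\big)\Big].\tag{21}$$

**Step 4: zero mass.** Let $u_m$ be the solution with parameter $m$. The bounds in the proof of Lemma 4 are uniform for $m\in[0,1]$. The functions $w=\pm(u_m-u_0)$ satisfy $-\Delta w\le m|u_m|-\lambda w^3/4$ where $w>0$. By (3),
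$$|u_m(x)-u_0(x)|\le C\Big(m\sup_{B(x,r)}|u_m|\Big)^{1/3}+C/r .$$
Let $m\downarrow0$ and then $r\to\infty$. This shows that $u_m(x)\to u_0(x)$ in every $L^p$, uniformly in $x$. So (21) also holds for $m=0$.

**Step 5: identification.** For $d=2$, (21) says that the law $\nu$ of $u(0)$ satisfies $\nu'=-4\pi V'\nu$ as a distribution. Hence $\nu\propto e^{-4\pi V}$.

Let $d=3$. Since $\varphi$ is continuous, (21) extends by mollification to compactly supported, continuous, piecewise linear $g$. Fix $T$ and a partition of $[-T,T]$. Write $\varphi=\varphi_1+\varphi_2$ on this interval, where $\varphi_1$ is the linear interpolation at the nodes.

Condition on $\varphi_2$ and $\varphi(\pm T)$. These are unchanged when the hat function of an interior node is added to $\varphi$. Apply (21) with these hat functions. It shows that the conditional law $\nu$ of the interior node values satisfies $\nabla\nu=-\nu\,\nabla\mathcal S$, where
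$$\mathcal S=4\pi\int_{-T}^T\Big(\tfrac12\varphi_1'^2+V(\varphi_1+\varphi_2)\Big).$$
Thus $\nu\propto e^{-\mathcal S}$.

As the mesh tends to zero, $\varphi_2\to0$ uniformly, almost surely. Since $V$ is bounded below, bounded convergence identifies the law of $\varphi$ on $[-T,T]$ given $\varphi(\pm T)$. It is the Brownian bridge with variance parameter $1/(4\pi)$, weighted by $\exp(-4\pi\int V(\varphi))$.

By the Feynman–Kac formula, its finite-dimensional densities are normalized products of kernels of $e^{-t\mathcal H}$. The operator $\mathcal H$ has discrete spectrum and a simple, strictly positive ground state. Therefore, as $t\to\infty$,
$$e^{-t(\mathcal H-E_0)}(a,\cdot)\to\Omega_0(a)\,\Omega_0\quad\text{in }L^2,$$
locally uniformly in $a$. The endpoint values $\varphi(\pm T)$ are tight, by stationarity. Letting $T\to\infty$ shows that $\varphi$ is the stationary ground-state diffusion of $\mathcal H$. Rotation invariance gives the result on every line. ∎
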